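\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\def\cN{\mathcal N}

\begin{document}

\title[Vlasov--Poisson System with Reflecting Walls and Obstacles]
{Uniqueness of Bounded Solutions to the Vlasov--Poisson System on Domains with Reflecting Walls and Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness for the 3D Vlasov--Poisson system with specular reflection and a prescribed normal electric field, for all bounded initial data with bounded velocities. The domain is a smooth convex container from which finitely many convex obstacles may be removed, with the outer wall attracting the particles and the obstacles repelling them. Earlier results required a convex domain and differentiable data vanishing near the grazing set. Uniqueness holds among all bounded weak solutions with bounded spatial density.
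\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the Vlasov--Poisson system
\begin{gather}
\partial_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0, \label{1.1}\\
E=-\nabla\phi,\qquad -\Delta\phi=\rho:=\int_{\R^3}f\,dv \label{1.2}
\end{gather}
on a bounded connected open set $\Omega\subseteq\R^3$ with $C^\infty$ boundary. It describes a collisionless gas of charged particles with phase space density $f(t,x,v)\ge0$, spatial density $\rho$, and electric field $E$. The particles are reflected specularly by the boundary, and the normal component of the field is prescribed there:
\begin{equation}\label{1.3}
f(t,x,v)=f(t,x,\mathcal R_xv)\qquad\text{and}\qquad E\cdot n=h\qquad\text{for }x\in\partial\Omega.
\end{equation}
Here $n$ is the outer unit normal, $\mathcal R_xv:=v-2(v\cdot n)n$, and $h\in C^\infty(\partial\Omega)$. The initial value $f_0$ must obey Gauss's law
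\begin{equation}\label{1.4}
M:=\int_{\Omega\times\R^3}f_0\,dx\,dv=\int_{\partial\Omega}h.
\end{equation}

On $\R^3$, global solutions were obtained in \cite{Pfa,Sch,LP}. Loeper \cite{Loe} showed that weak solutions with bounded $\rho$ are unique, which is the kinetic counterpart of Yudovich's theorem for the 2D Euler equations \cite{Yud}. Weak solutions also exist on domains with boundaries (see \cite{Ale,BA,Wec,FR}), but there the question of uniqueness is complicated by the \emph{grazing set}
\[
\gamma_0:=\{(x,v)\in\partial\Omega\times\R^3\mid v\cdot n(x)=0\}.
\]
Near a convex wall, a trajectory close to $\gamma_0$ bounces arbitrarily many times in unit time. Near a concave wall, a tangent trajectory carries a singularity of the flow into the interior. Guo showed that boundaries can create singularities even in one dimension \cite{G95}.

The existing well-posedness theory in three dimensions avoids both phenomena. Global classical solutions with specular reflection were constructed on the half-space by Guo \cite{G94} and by Hwang and Vel\'azquez \cite{HV09}. The latter authors then solved \eqref{1.1}--\eqref{1.3} with $h>0$ on uniformly convex $C^5$ domains \cite{HV10}. The Dirichlet condition for $\phi$ was treated in \cite{HJV}, and Cesbron and Iacobelli \cite{CI} handled both conditions on uniformly convex $C^{2,1}$ domains. These results on bounded domains assume that $f_0$ is $C^{1,\mu}$, compactly supported, and \emph{constant near $\gamma_0$}. Since $\gamma_0$ is connected and unbounded, the constant must be zero. So no particles may move almost tangentially along the wall, which excludes even a truncated Maxwellian filling the container. Apart from one-dimensional results such as \cite{GN}, we know of no global uniqueness theorem that dispenses with this hypothesis, or that applies to a non-convex domain.

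Our main result does both, and it requires no regularity of $f_0$. Weak solutions are defined in Subsection \ref{S2.1}; by definition, $f$ and $\rho$ are bounded on bounded time intervals.

\begin{theorem}\label{T}
Let $0\le f_0\in L^\infty(\Omega\times\R^3)$ vanish for all large $|v|$ and satisfy \eqref{1.4}.

(i) There is a global weak solution to \eqref{1.1}--\eqref{1.3} with initial value $f_0$, and a constant $C$ such that this solution vanishes when $|v|\ge C(1+t)^9$.

(ii) Assume that $\Omega=\Omega_0\setminus\bigcup_{j=1}^m\overline\Omega_j$ for some $m\ge0$, where $\Omega_0,\dots,\Omega_m$ are smooth bounded convex open sets and $\overline\Omega_1,\dots,\overline\Omega_m\subseteq\Omega_0$ are pairwise disjoint. Assume also that $h>0$ on $\partial\Omega_0$ and $h<0$ on $\partial\Omega_1,\dots,\partial\Omega_m$. Then the weak solution with initial value $f_0$ is unique.
\end{theorem}

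{\it Remarks.}
1. When $m=0$, this is the problem from \cite{HV10}, without the flatness and differentiability of $f_0$ and without uniform convexity (for the last point, see the remark after the Velocity Lemma in \cite{CI}). We do assume more boundary smoothness than \cite{HV10,CI}. When $m\ge1$, the sign condition says that the obstacles repel the particles. An example is a plasma between two spheres, with the inner one charged like the plasma.
\smallskip

2. The hypotheses in (ii) ensure that the quantity $g$ in \eqref{2.8} below never vanishes. We do not treat walls on which $g$ changes sign. Nor do we treat the Dirichlet condition, for which $E\cdot n$ is unknown and in general only log-Lipschitz on $\partial\Omega$.
\smallskip

3. The main point is (ii). The proof of (i), which needs no convexity, adapts the method of Pfaffelmoser and Schaeffer \cite{Pfa,Sch}, as did \cite{HV10,CI} on convex domains. See also \cite{Wu} for propagation of moments with specular reflection.
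\smallskip

Our starting point is an idea from the theory of the 2D Euler equations on singular domains. Lacave \cite{Lac} used the stream function of a signed vorticity as a Lyapunov functional, and Han and Zlato\v s \cite{HZ} made this work on very rough domains. The stream function is the Hamiltonian of the particle motion, so it changes along a trajectory only through its explicit time dependence. The sign condition makes it control the distance to the singular set. And the transport equation bounds its time derivative, up to a logarithm, using only boundedness of the vorticity.

Near the outer wall, we give this role to the Hamiltonian of the normal motion. Functionals of this kind go back to Guo's Velocity Lemma \cite{G94}. In \cite{HZ}, as in the kinetic papers above, the functional keeps the non-constant part of the solution away from the singular set. The new step is to apply the same mechanism to its \emph{first variation}. After one normal form correction, this bounds the derivative of a particle's position with respect to its initial velocity by $Ce^{CLt}$, however often it bounces, where $L$ is the space-time Lipschitz constant of the field. Related bounds were proved in \cite{GKTT} without a field and in \cite{Cao} for $C^2$ fields. We need the linear dependence on $L$, because it lets us absorb a logarithmic loss.

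At an obstacle no such bound is possible, since a bounce with normal speed $\omega$ amplifies perturbations by $\omega^{-1}$. For free motion, this singularity was controlled by averaging in \cite{KL,AL}. In our setting the rough field may focus many trajectories onto the grazing set. We overcome this by also averaging in time, through a $TT^*$ argument of the type used for X-ray transforms.

Section \ref{S2} states these estimates and derives Theorem \ref{T}(ii) from them by duality. They are proved in Section \ref{S3}, and Theorem \ref{T}(i) is proved in Section \ref{S4}.

\section{Proof of Theorem \ref{T}(ii)}\label{S2}

The first two subsections apply to any smooth $\Omega$ and $h$. We write $\cO:=\Omega\times\R^3$, $z=(x,v)$, and $\cL_F:=\partial_t+v\cdot\nabla_x+F\cdot\nabla_v$. A function is \emph{specular} if it is invariant under $v\mapsto\mathcal R_xv$ when $x\in\partial\Omega$.

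\subsection{Weak solutions and regularization of the field}\label{S2.1}

A \emph{weak solution} is a function $f\ge0$ such that $f$ and $\rho$ are bounded on bounded time intervals, $\int_\Omega\rho(t,x)dx=M$ for a.e.\ $t$, and
\[
\int_0^\infty\!\!\int_\cO f\,\cL_E\psi\,dz\,dt=-\int_\cO f_0\,\psi(0,\cdot)\,dz
\]
for all specular $\psi\in C_c^\infty([0,\infty)\times\overline\cO)$. Here $E$ is determined by \eqref{1.2} and $E\cdot n=h$, and it is bounded on bounded time intervals. After a change on a null set of times, $f$ is weak-$*$ continuous in time, and for all $0\le t_0<t_1$ we have
\begin{equation}\label{2.1}
\int_\cO (f\psi)(t_1,z)\,dz-\int_\cO (f\psi)(t_0,z)\,dz=\int_{t_0}^{t_1}\!\!\int_\cO f\,\cL_E\psi\,dz\,dt.
\end{equation}

Weak solutions have bounded velocities on each $[0,T]$. Indeed, let $f_0=0$ for $|v|>P_0>0$, and let $\theta$ be smooth and non-increasing, equal to 1 on $(-\infty,P_0]$ and to 0 on $[P_0+1,\infty)$. Then $\psi:=\theta(|v|-t\|E\|_{L^\infty((0,T)\times\Omega)})$ satisfies $\cL_E\psi\ge0$. Hence $\int f\psi\,dz\ge M=\int f\,dz$ at each time, and $f$ vanishes wherever $\psi$ does.

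Let $H_s(x,x')$ be the Neumann heat kernel of $\Omega$. We will use the classical bounds \cite{EI}
\[
|\partial_x^\alpha\partial_{x'}^{\alpha'}H_s(x,x')|\le Cs^{-(3+|\alpha|+|\alpha'|)/2}e^{-c|x-x'|^2/s}\qquad(0<s\le1,\ |\alpha|+|\alpha'|\le2),
\]
as well as exponential decay of $H_s-|\Omega|^{-1}$ and its derivatives as $s\to\infty$. For $\eps\in[0,e^{-1}]$ let
\[
N_\eps(x,x'):=\int_{\eps^2}^\infty\left(H_s(x,x')-|\Omega|^{-1}\right)ds,
\]
and let $N_\eps$ also denote the operator with this kernel. The kernel is symmetric and positive semidefinite. For $\eps>0$ it is smooth on $\overline\Omega^2$ and has zero normal derivative. Integration in $s$ gives
\begin{gather}
|N_\eps|\le \frac C{|x-x'|},\qquad |\nabla_xN_\eps|\le \frac C{|x-x'|^2},\qquad |\nabla_x^2N_\eps|+|\nabla_x\nabla_{x'}N_\eps|\le \frac C{(\eps+|x-x'|)^3},\label{2.2}\\
\int_\Omega|\nabla_x(N_\eps-N_\delta)(x,x')|\,dx'\le C\eps\qquad(0\le\delta\le\eps).\label{2.3}
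\end{gather}
Fix a smooth $\phi^0$ with $-\Delta\phi^0=M|\Omega|^{-1}$ and $-\partial_n\phi^0=h$. Then $E=-\nabla(\phi^0+N_0\rho)$.

\begin{lemma}\label{L1}
If $f$ is a weak solution and $T<\infty$, then there is $C$ such that for all $\eps\in(0,e^{-1}]$, the field $F_\eps:=-\nabla(\phi^0+N_\eps\rho)$ satisfies $F_\eps\cdot n=h$ on $\partial\Omega$ and
\[
|F_\eps|\le C,\qquad |F_\eps-E|\le C\eps,\qquad|\partial_tF_\eps|+|\nabla_xF_\eps|\le C|\ln\eps|
\]
on $[0,T]\times\overline\Omega$. In particular, $E$ is continuous there.
\end{lemma}

\begin{proof}
Only the bound on $\partial_tF_\eps$ is not immediate from \eqref{2.2} and \eqref{2.3}. The current $j:=\int vf\,dv$ is bounded, and \eqref{2.1} with test functions independent of $v$ on the support of $f$ yields
\[
\partial_tF_\eps(t,x)=-\int_\Omega\big(j(t,x')\cdot\nabla_{x'}\big)\nabla_xN_\eps(x,x')\,dx'.
\]
So this bound also follows from \eqref{2.2}.
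\end{proof}

\subsection{Trajectories and coordinates near the boundary}

Let $F$ and $\nabla_xF$ be continuous on $[0,T]\times\overline\Omega$. A \emph{trajectory} $(X,V)$ solves $\dot X=V$ and $\dot V=F(t,X)$, with $V$ replaced by $\mathcal R_XV$ at each transversal contact with $\partial\Omega$ (a \emph{bounce}). It is \emph{regular} on a time interval if it has finitely many contacts there and all are transversal. We denote by $Z_{t,s}(z)=(X_{t,s}(z),V_{t,s}(z))$ the state at time $t$ of the trajectory that is at $z$ at time $s$.

By the implicit function theorem, regular trajectories are stable under perturbations of $z$ and $F$, and they are $C^1$ in $z$ except at bounce times. By Liouville's theorem, $Z_{t,s}$ preserves Lebesgue measure. Moreover, if $\beta=(s,q,v)$ consists of the time, place, and incoming velocity of a bounce, and $z$ is the state of the same trajectory at some fixed time, then
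\begin{equation}\label{2.4}
dz=\omega(\beta)\,d\beta,\qquad\text{where}\quad\omega(\beta):=v\cdot n(q)\quad\text{and}\quad d\beta:=ds\,dq\,dv.
\end{equation}

Almost every trajectory is regular on $[0,T]$. To see this, consider bounded speeds and (by symmetry) forward times. Let $U_k$ be the set of $z$ whose first $k$ contacts exist and are transversal. The maps taking $z\in U_k$ to its $k$-th bounce are injective and have disjoint ranges, so \eqref{2.4} gives $\sum_k|U_k|<\infty$. Thus $\bigcap_kU_k$ is null. The points leading to a tangential contact after finitely many bounces lie in countably many $C^1$ images of the five-dimensional set $[0,T]\times\gamma_0$, so they also form a null set.

Let $y:={\rm dist}(x,\partial\Omega)$, and take $y_0>0$ small. Each $x$ in the collar $U:=\{y\le y_0\}$ is uniquely written as $x=q-yn(q)$ with $q\in\partial\Omega$. Let $\Pi(q)$ be the orthogonal projection onto the tangent plane at $q$, and let $S(q):=Dn(q)$ be the shape operator, extended by $Sn=0$. Define
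\[
w:=-v\cdot n,\qquad p:=(\Pi-yS)v,\qquad\xi:=(q,p)\in T\partial\Omega\subseteq\R^6.
\]
Then $(\xi,y,w)$ are smooth coordinates on $U\times\R^3$, and reflection is the map $w\mapsto-w$ at $y=0$. With $u:=\Pi v=(1-yS)^{-1}p$, a trajectory in $U$ satisfies $\dot y=w$ and
\begin{equation}\label{2.5}
\dot q=(1-yS)^{-2}p,\qquad
\dot p=(\Pi-yS)F-(u\cdot S\dot q)n-y(\partial_{\dot q}S)u,\qquad
\dot w=-F\cdot n-u\cdot S\dot q.
\end{equation}
(In the computation of $\dot p$, the terms containing $w$ add up to $w[S-S(1-yS)-yS^2]\dot q=0$, where we used $(\partial_{\dot q}S)n=-S^2\dot q$.) We write this as
\begin{equation}\label{2.6}
\dot\xi=A(t,\xi,y),\qquad\dot y=w,\qquad\dot w=-G(t,\xi,y),
\end{equation}
and stress that $A$ and $G$ do not depend on $w$. If $F\cdot n=h$ on $\partial\Omega$, then
\begin{equation}\label{2.8}
G(t,\xi,0)=g(\xi):=h(q)+p\cdot S(q)p
\end{equation}
is a smooth function that depends on neither $t$ nor $F$.

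These coordinates also show that \eqref{2.1} holds for any $\psi\in W^{1,1}((t_0,t_1)\times\cO)$ with bounded velocity support and specular trace. Indeed, localize $\psi$ in $x$. Near $\partial\Omega$, extend it to $y<0$ by $\psi(t,\xi,y,w):=\psi(t,\xi,-y,-w)$, which is a $W^{1,1}$ function because the traces match. Mollification with a kernel even in $(y,w)$ then gives smooth specular functions converging to $\psi$ in $W^{1,1}$, and hence also in $C([t_0,t_1];L^1)$. Since $f$ and $E$ are bounded, we can pass to the limit in \eqref{2.1}.

\subsection{Estimates on trajectories and conclusion of the proof}\label{S2.3}

Assume now the hypotheses of Theorem \ref{T}(ii). Let $f^1,f^2$ be weak solutions with initial value $f_0$, potentials $\phi^1,\phi^2$, and fields $E^1,E^2$. Fix $T<\infty$ and $P$ such that both solutions vanish for $|v|\ge P$ on $[0,T]$. Let $F:=F_\eps$ be obtained from $f^1$ as in Lemma \ref{L1}, and let
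\[
L:=|\ln\eps|.
\]
Until the end of Section \ref{S3}, all trajectories are those of $F$. Constants may depend on $\Omega,h,T,f^1,f^2$, but not on $\eps$.

Let $h_0:=\min|h|>0$. We have $S\ge0$ on $\partial\Omega_0$ and $S\le0$ on the obstacles. Since $E^1$ is continuous, we can decrease $y_0$ so that for all small $\eps$,
\begin{equation}\label{2.9}
g\ge h_0\ \text{ on the outer wall},\qquad \dot w\ge\tfrac12h_0\ \text{ in the collars of the obstacles}.
\end{equation}
Choose $\tau_0>0$ so that during any time interval of length $\tau_0$, speeds change by at most 1, and trajectories with speed at most $P+2$ move by at most $y_0/2$.

We will find $\tau_1\in(0,\tau_0]$ such that $f^1(t_0)=f^2(t_0)$ implies $f^1=f^2$ on $[t_0,t_0+\tau_1]$, whenever $[t_0,t_0+\tau_0]\subseteq[0,T]$. Since $\tau_1$ will not depend on $t_0$ and $T$ is arbitrary, this proves the theorem. We shift time so that $t_0=0$, let $I:=[0,\tau_0]$, and only consider trajectories whose speed is at most $P+1$ at some time in $I$. If such a trajectory touches a component of $\partial\Omega$, then it stays in the collar of that component throughout $I$. Near an obstacle $w$ is increasing by \eqref{2.9}, so the trajectory has only one contact. If that contact is tangential, we continue the trajectory without reflection.

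The proof rests on the next three lemmas, which are proved in Section \ref{S3}. In the first one, $(\delta X,\delta V)$ denotes the derivative of a trajectory with respect to a parameter in its initial condition.

\begin{lemma}\label{L2}
There is $C_1$ such that the following holds for $t<t_1$ in $I$. A trajectory with $X(t)\in\Omega$ is regular on $[t,t_1]$ unless it touches an obstacle tangentially. Assume that it is regular and $X(t_1)\in\Omega$.

(a) If it has no bounce at an obstacle during $(t,t_1)$, then
\[
|\delta X(t_1)|+y(t_1)^{1/2}|\delta V(t_1)|\le C_1e^{C_1L(t_1-t)}\left(y(t)^{-1/2}|\delta X(t)|+|\delta V(t)|\right).
\]

(b) If it has such a bounce, with normal speed $\omega$, then
\[
|\delta X(t_1)|+|\delta V(t_1)|\le C_1\omega^{-1}e^{C_1L(t_1-t)}\left(|\delta X(t)|+|\delta V(t)|\right).
\]
\end{lemma}

Let $\cB$ be the set of bounces $\beta=(s,q,v)$ at the obstacles with $s\in I$ and $\omega(\beta)\ge\eps^2$, and let $Z^\beta=(X^\beta,V^\beta)$ be the trajectory with bounce $\beta$. For $\lambda>0$ and a Borel function $a\ge0$ on $I\times\Omega$, define
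\[
a_-(\beta):=\int_0^se^{-\lambda(s-t)}a(t,X^\beta(t))\,dt,\qquad a_+(\beta):=\int_s^{\tau_0}e^{-\lambda(t-s)}a(t,X^\beta(t))\,dt.
\]

\begin{lemma}\label{L3}
There are $C$ and $K_0\ge1$ such that if $K\ge K_0$ and $\lambda=KL$, then for all such $a$,
\[
\int_\cB(a_-^2+a_+^2)\,d\beta\le CK^{-1/2}\|a\|_{L^2(I\times\Omega)}^2.
\]
\end{lemma}

\begin{lemma}\label{L4}
Let $t_1\in I$, and let either $\Theta\in C_c^\infty(\cO)$ or $\Theta=\Theta(x)\in C^1(\overline\Omega)$. Then $\psi(t,z):=\Theta(Z_{t_1,t}(z))$ belongs to $W^{1,1}((0,t_1)\times\Omega\times\{|v|<P+1\})$, has a specular trace, and satisfies $\cL_F\psi=0$ almost everywhere.
\end{lemma}

Multiply $\psi$ from Lemma \ref{L4} by a radial cutoff in $v$ that equals 1 for $|v|\le P$, and use it in \eqref{2.1} for both solutions. Since $f^1(0)=f^2(0)$, we obtain
\begin{equation}\label{2.10}
\int_\cO(f^1-f^2)(t_1,z)\,\Theta(z)\,dz=\int_0^{t_1}\!\!\int_\cO\left[f^1(E^1-F)-f^2(E^2-F)\right]\cdot\nabla_v\psi\,dz\,dt.
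\end{equation}
Let $b:=|E^1-E^2|$ and $a:=|E^1-F|+|E^2-F|\le b+C\eps$. We first take $\Theta:=\phi^1(t_1,\cdot)-\phi^2(t_1,\cdot)$. Since $\partial_n\Theta=0$, the left-hand side of \eqref{2.10} equals $\|b(t_1)\|_{L^2}^2$. Lemma \ref{L2} with $\delta X(t)=0$ now gives
\[
\|b(t_1)\|_{L^2}^2\le C\int_0^{t_1}\!\!\int_{|v|\le P}\omega^{-1}e^{C_1L(t_1-t)}a(t,x)\,b(t_1,X_{t_1,t}(z))\,dz\,dt,
\]
where we set $\omega:=1$ in case (a). Let $K\ge K_0$ and $\lambda:=KL$, and define $\tilde a:=e^{-(K+C_1)Lt}a$ and $\tilde b:=e^{-(K+C_1)Lt}b$. With $\|\cdot\|$ the norm of $L^2(I\times\Omega)$, integration in $t_1$ yields
\[
\|\tilde b\|^2\le C\int_0^{\tau_0}\!\!\int_0^{t_1}\!\!\int_{|v|\le P}\omega^{-1}e^{-\lambda(t_1-t)}\tilde a(t,x)\,\tilde b(t_1,X_{t_1,t}(z))\,dz\,dt\,dt_1.
\]

We split this integral into three parts. Trajectories from case (a) contribute at most $C\lambda^{-1}\|\tilde a\|\|\tilde b\|$, by the Cauchy--Schwarz inequality, preservation of measure, and Young's inequality in time. In case (b) we have $\omega^{-1}dz=d\beta$ by \eqref{2.4}. So trajectories with $\omega<\eps^2$ contribute at most $C\eps^2$, because $a$ and $b$ are bounded. By Lemma \ref{L3}, the remaining ones contribute at most
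\[
C\int_\cB\tilde a_-\tilde b_+\,d\beta\le CK^{-1/2}\|\tilde a\|\|\tilde b\|.
\]
Since $\|\tilde a\|\le\|\tilde b\|+C\eps$, it follows that
\[
\|\tilde b\|^2\le CK^{-1/2}\|\tilde b\|^2+C\eps^2,
\]
with $C$ independent of $K$. We now fix $K$ so large that $CK^{-1/2}\le\frac12$, and obtain $\|\tilde b\|\le C\eps$. Let $\tau_1:=\min\{\tau_0,\frac1{2(K+C_1)}\}$. Then $\|b\|_{L^2((0,\tau_1)\times\Omega)}\le C\eps^{1/2}$, and $\eps\to0$ shows that $E^1=E^2$ on $[0,\tau_1]$.

Finally, take $t_1\le\tau_1$ and any $\Theta\in C_c^\infty(\cO)$ in \eqref{2.10}. Lemma \ref{L2} gives $|\nabla_v\psi|\le C_\Theta\,\omega^{-1}\eps^{-1/2}$, and $\int_{|v|\le P}\omega^{-1}dz\le C$ by \eqref{2.4}. Since now $|E^i-F|\le C\eps$ for $i=1,2$, the right-hand side of \eqref{2.10} is $O(\eps^{1/2})$. Hence $f^1(t_1)=f^2(t_1)$, and the proof is finished.

\section{Proofs of Lemmas \ref{L2}--\ref{L4}}\label{S3}

\subsection{Proof of Lemma \ref{L2}}

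If the trajectory does not meet $\partial\Omega$ during $[t,t_1]$, then (a) follows from Gronwall's inequality. So assume that it stays in one component of $U$. By Lemma \ref{L1} and \eqref{2.5}, at the speeds considered here $A$ and $G$ are bounded by $C$, and are Lipschitz in $(t,\xi,y)$ with constant $CL$.

Let $\zeta:=\delta\xi$ and $\eta:=\delta y$, so that $\dot\eta=\delta w$. Between bounces, \eqref{2.6} gives
\begin{equation}\label{3.1}
|\dot\zeta|+|\ddot\eta|\le CL(|\zeta|+|\eta|).
\end{equation}
At a bounce we have $y=0$ and $w^+=-w^-$, where the superscripts denote one-sided limits. Differentiating $y=0$ shows that the variation of the bounce time is $-\eta^-/w^-=-\eta^+/w^+$. Since $A$ and $G$ have no jump, differentiating $\xi^+=\xi^-$ and $w^+=-w^-$ then gives
\begin{equation}\label{3.2}
\zeta^+=\zeta^-,\qquad\eta^+=-\eta^-,\qquad\dot\eta^+=-\dot\eta^--\frac{2g\eta^-}{w^-}.
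\end{equation}
Near an obstacle there is only one contact, so \eqref{3.1} and \eqref{3.2} prove (b).

It remains to consider the outer wall. Along the trajectory let
\[
R:=G-g,\qquad\Gamma:=\frac d{dt}g(\xi)=Dg(\xi)A(t,\xi,y).
\]
Then \eqref{2.8}, smoothness of $g$, and the bounds on $A$ and $G$ show that
\begin{equation}\label{3.3}
|R|\le CLy,\qquad|\Gamma|\le C,\qquad|\dot\Gamma|\le CL.
\end{equation}
(The function $\Gamma$ is Lipschitz in time across bounces, because $A$ does not depend on $w$.) Our Lyapunov functional is
\[
J:=w^2+2g(\xi)y,
\]
which is twice the Hamiltonian of the normal motion. It is continuous at bounces, and \eqref{2.9} gives $w^2+2h_0y\le J\le C$. Therefore
\begin{equation}\label{3.4}
|\dot J|=|2\Gamma y-2wR|\le CLJ.
\end{equation}
So $J$ is bounded below by a positive number along the trajectory, and hence so is $|w|$ at all contacts. As $|\dot w|\le C$, bounces cannot accumulate, and the trajectory is regular.

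We now introduce
\[
e:=w\dot\eta+g\eta\qquad\text{and}\qquad\sigma:=w\eta-2y\dot\eta.
\]
Note that $e$ is the variation of $J/2$ with $g$ frozen. By \eqref{3.2}, both $e$ and $\sigma$ are continuous at bounces. They determine the normal variation via
\begin{equation}\label{3.5}
\eta=\frac{2ye+w\sigma}J,\qquad\dot\eta=\frac{we-g\sigma}J,
\end{equation}
and they satisfy
\begin{equation}\label{3.6}
\dot e=\Gamma\eta-R\dot\eta+w\ddot\eta,\qquad\dot\sigma=-e-R\eta-2y\ddot\eta.
\end{equation}
The part $\Gamma w\sigma/J$ of the term $\Gamma\eta$ is too large to be estimated directly. But $w=\dot y$, so we can remove it by passing to
\[
\tilde e:=e-\frac{\Gamma y\sigma}J.
\]
This function is also continuous at bounces, and
\begin{equation}\label{3.7}
\frac{d\tilde e}{dt}=\frac{2\Gamma ye}J-R\dot\eta+w\ddot\eta-\frac yJ\left(\dot\Gamma\sigma+\Gamma\dot\sigma-\Gamma\sigma\frac{\dot J}J\right).
\end{equation}

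Let
\[
\cN:=|\zeta|+J^{-1/2}(|\tilde e|+|\sigma|).
\]
From $y\le CJ$, $|w|\le J^{1/2}\le C$, \eqref{3.5}, and \eqref{3.1} we obtain
\begin{equation}\label{3.8}
|e|+|\sigma|\le CJ^{1/2}\cN,\qquad|\eta|\le C\cN,\qquad|\dot\eta|\le CJ^{-1/2}\cN,\qquad|\dot\zeta|+|\ddot\eta|\le CL\cN.
\end{equation}
Together with \eqref{3.3} and \eqref{3.6}, this yields $|\dot\sigma|\le CLJ^{1/2}\cN$. Then \eqref{3.3}, \eqref{3.4}, and \eqref{3.8} show that each term in \eqref{3.7} is also at most $CLJ^{1/2}\cN$ in absolute value. Using \eqref{3.4} once more, we get $|\dot\cN|\le CL\cN$ almost everywhere. Since $\cN$ is continuous at bounces,
\[
\cN(t_1)\le e^{CL(t_1-t)}\cN(t).
\]
The definitions of $e$ and $\sigma$ give $\cN\le C(|\zeta|+|\dot\eta|+J^{-1/2}|\eta|)\le C(y^{-1/2}|\delta X|+|\delta V|)$, while \eqref{3.8} gives $|\delta X|+y^{1/2}|\delta V|\le C\cN$. This proves (a).

\subsection{Proof of Lemma \ref{L3}}

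By time reversal it suffices to estimate $a_-$, and we may consider one obstacle at a time. Fix $t\in I$. If $z=Z^\beta(t)$ for some $\beta=(s,q,v)\in\cB$ with $s>t$, let
\[
W_t(z):=e^{-\lambda(s-t)}\omega(\beta)^{-1},
\]
and let $W_t(z):=0$ otherwise. We first show that each ball $B\subseteq\R^6$ of radius $r$ satisfies
\begin{equation}\label{3.9}
\int_BW_t^2\,dz\le CLr^5.
\end{equation}

By \eqref{2.4}, this integral equals the integral of $e^{-2\lambda(s-t)}\omega^{-1}d\beta$ over those $\beta\in\cB$ with $s>t$ and $Z^\beta(t)\in B$. Writing $v=\omega n(q)+u$, we have $d\beta=d\omega\,ds\,dq\,du$. Fix $\omega$ and an integer $k\ge0$. Let $\beta,\beta'$ be two such bounces with normal speed $\omega$, and with times
\[
t+\frac kL\le s\le s'\le t+\frac{k+1}L.
\]
Neither trajectory bounces before time $s$, so just before this time their states differ by at most $r_k:=Ce^{Ck}r$. Hence the second one then has $w\ge-\omega-Cr_k$. Its $w$ increases at rate at least $h_0/2$ and equals $-\omega$ just before time $s'$, which gives $s'-s\le Cr_k$. It follows that also $|q-q'|+|v-v'|\le Cr_k$. So for fixed $\omega$ and $k$, the triples $(s,q,u)$ form a set of diameter at most $Cr_k$ in a bounded part of the five-dimensional manifold $I\times T\partial\Omega$. Therefore
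\[
\int_BW_t^2\,dz\le C\sum_{k\ge0}e^{-2Kk}r_k^5\int_{\eps^2}^{P+2}\frac{d\omega}\omega\le CLr^5
\]
when $K_0$ is large enough, which is \eqref{3.9}.

Next, let $t'\in I$ with $0<\tau:=t-t'\le\lambda^{-1}$. We claim that
\begin{equation}\label{3.10}
Q(t,t'):=\int_\cO W_t(z)\,a(t,x)\,a(t',X_{t',t}(z))\,dz\le C\left(\frac L\tau\right)^{1/2}\|a(t)\|_{L^2}\|a(t')\|_{L^2}.
\end{equation}
Trajectories with $W_t(z)\ne0$ do not bounce during $[t',t]$, and $L\tau^2\le K^{-2}$. So if $K_0$ is large, any two of them passing through the same $x$ at time $t$ satisfy
\begin{equation}\label{3.11}
|X_{t',t}(x,v)-X_{t',t}(x,v')|\ge\tfrac12\tau|v-v'|.
\end{equation}
Partition $\R^3$ into cubes $D_i$ of side $\tau$, and let $D_i^*$ be the concentric cubes of side $(2P+5)\tau$. Then $X_{t',t}(z)\in D_i^*$ when $x\in D_i$, so \eqref{3.11} yields
\[
\int_{x\in D_i,\ W_t\ne0}a(t,x)^2a(t',X_{t',t}(z))^2\,dz\le C\tau^{-3}\|a(t)\|_{L^2(D_i)}^2\|a(t')\|_{L^2(D_i^*)}^2,
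\]
with $a$ extended by zero. The set $D_i\times\{|v|\le P+2\}$ is covered by $C\tau^{-3}$ balls of radius $\tau$, so \eqref{3.9} gives $\int_{x\in D_i}W_t^2\,dz\le CL\tau^2$. We apply the Cauchy--Schwarz inequality on each $D_i\times\R^3$ and then in the sum over $i$. Since the $D_i^*$ have bounded overlap, \eqref{3.10} follows.

Finally, split the integral defining $a_-(\beta)$ into the intervals $I_k:=\{t\in I\mid k\le\lambda(s-t)<k+1\}$. The Cauchy--Schwarz inequality in $k$ gives
\begin{align*}
a_-(\beta)^2&\le C\sum_{k\ge0}\left(\int_{I_k}e^{-\lambda(s-t)/2}a(t,X^\beta(t))\,dt\right)^2\\
&\le C\iint_{0<t'<t<s,\ t-t'\le1/\lambda}e^{-\lambda(s-t)}a(t,X^\beta(t))\,a(t',X^\beta(t'))\,dt'\,dt.
\end{align*}
Integrating over $\cB$ and using \eqref{2.4}, \eqref{3.10}, and Young's inequality, we obtain
\[
\int_\cB a_-^2\,d\beta\le C\iint_{0<t-t'\le1/\lambda}Q(t,t')\,dt'\,dt\le C\|a\|_{L^2(I\times\Omega)}^2\int_0^{1/\lambda}\left(\frac L\tau\right)^{1/2}d\tau.
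\]
The last integral equals $2K^{-1/2}$, which proves the lemma.

\subsection{Proof of Lemma \ref{L4}}

Here $\eps$ is fixed. The function $\Theta$ is Lipschitz and specular, so $\psi$ is Lipschitz near each point whose trajectory is regular on $[t,t_1]$. This includes almost all boundary points, and $\psi$ is specular at these. Since $\psi$ is constant along trajectories, $\cL_F\psi=0$ almost everywhere. In both cases $|\delta\Theta|\le C_\Theta(|\delta X|+y^{1/2}|\delta V|)$, so Lemma \ref{L2} and $\cL_F\psi=0$ give
\[
|\nabla_{t,z}\psi|\le C_{\eps,\Theta}\left(y^{-1/2}+\omega^{-1}\right)
\]
almost everywhere, again with $\omega:=1$ in case (a). The right-hand side is integrable by \eqref{2.4}.

By Lemma \ref{L2}, the remaining interior points $(t,z)$ form the set $\Sigma$ of those whose trajectories touch an obstacle tangentially at some time $s\in[t,t_1]$. These trajectories are parametrized by $t$, $s$, and the point of contact in $\gamma_0$. So $\Sigma\subseteq\R^7$ lies in a Lipschitz image of a bounded six-dimensional set, and almost every line parallel to a coordinate axis meets it in finitely many points.

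Moreover, $\psi$ is continuous at each point of $\Sigma$. Indeed, nearby trajectories have at most one bounce, and its normal speed tends to zero as their initial points approach the given one. The jump in their velocity therefore tends to zero as well. Hence $\psi$ is locally absolutely continuous on almost every line parallel to a coordinate axis, and its gradient is integrable. So $\psi\in W^{1,1}$.

\section{Proof of Theorem \ref{T}(i)}\label{S4}

Now $\Omega$ and $h$ are arbitrary, and $C$ depends only on $\Omega$, $h$, and $f_0$.

\subsection{Regularized solutions}

Fix $\eps\in(0,e^{-1}]$ and $T<\infty$. Consider all fields $F$ on $[0,T]\times\overline\Omega$ such that $F$ and $\nabla_xF$ are bounded by $K_1$ and Lipschitz in $(t,x)$ with constant $K_2$. They form a compact convex subset of $C([0,T];C^1(\overline\Omega))$. Map each such $F$ to the field
\[
(t,x)\mapsto-\nabla\phi^0(x)-\int_\cO\nabla_xN_\eps(x,X_{t,0}(z))f_0(z)\,dz,
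\]
where $X$ is the flow of $F$. Since $N_\eps$ is smooth and speeds are at most $P_0+K_1T$, this map preserves our set if we choose first $K_1$ and then $K_2$ large enough. It is continuous by dominated convergence, because almost all trajectories are regular and hence stable. Schauder's theorem now yields a fixed point $F$. Then $f(t,\cdot):=f_0\circ Z_{0,t}$ satisfies \eqref{2.1} with $E$ replaced by $F=-\nabla(\phi^0+N_\eps\rho)$.

Bounces preserve speed, so differentiation along trajectories shows that
\[
\int_\cO\left(\tfrac12|v|^2+\phi^0\right)f\,dz+\frac12\int_\Omega\rho\,N_\eps\rho\,dx
\]
is constant in time. The last term is non-negative, and it is initially bounded uniformly in $\eps$ by \eqref{2.2}. Thus $\int|v|^2f\,dz\le C$, and then $f\le\|f_0\|_{L^\infty}$ and the usual interpolation give $\|\rho(t)\|_{L^{5/3}}\le C$. If $0\le\tilde\rho\le\rho(t,\cdot)$ and $\tilde\rho\le C\ell^3$, then splitting the integral at $|x-x'|=\ell^{-5/3}$ and using H\"older's inequality yields
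\begin{equation}\label{4.1}
\int_\Omega\frac{\tilde\rho(x')}{|x-x'|^2}\,dx'\le C\ell^{4/3}.
\end{equation}

\subsection{A uniform bound on velocities}

Let $P\ge1$ be the smallest number such that $f$ vanishes for $|v|>P$ on $[0,T]$. We only consider regular trajectories with speeds at most $P$, since these carry all of $f$. By \eqref{2.2} and \eqref{4.1} we have $|F|\le CP^{4/3}$. With a small constant $c>0$, let
\[
\Delta:=cP^{-4/3},\qquad\nu:=P^{2/3},\qquad r(v):=P^{-1/6}(1+|v|)^{-2}.
\]
Fix a trajectory $(X,V)$ and an interval $I\subseteq[0,T]$ of length at most $\Delta$. We will show that
\begin{equation}\label{4.2}
\int_I\int_\cO\frac{f(s,x',v')}{|X(s)-x'|^2}\,dz'\,ds\le C\Delta P^{8/9}.
\end{equation}
Then \eqref{2.2} gives the same bound for $\int_I|F(s,X(s))|\,ds$. Summing over such intervals yields $P\le C+C(T+1)P^{8/9}$, and so
\begin{equation}\label{4.3}
P\le C(1+T)^9.
\end{equation}

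If $c$ is small, then during $I$ each trajectory moves by at most $y_0/16$ and its speed changes by at most $\frac12$. Call a trajectory \emph{near} if it comes within distance $y_0/8$ of $X$ at some time in $I$. If $y(X)<y_0/2$ at the start of $I$, then all near trajectories stay in $U$ during $I$, and we let $\Lambda(x,v):=(\dot q,|w|)$ with $\dot q$ from \eqref{2.5}. Otherwise none of them meets $\partial\Omega$ during $I$, and we let $\Lambda(x,v):=v$. In both cases $\Lambda$ is continuous along near trajectories and $|\dot\Lambda|\le CP^2$. So it changes by at most $\nu/20$ during $I$ if $c$ is small.

Points with $|X(s)-x'|\ge y_0/8$ contribute at most $C\Delta$ to \eqref{4.2}. We divide the others into three groups. The first is given by
\[
|\Lambda(x',v')-\Lambda(X(s),V(s))|\le\nu.
\]
For fixed $(s,x')$, this confines $v'$ to a set of measure at most $C\nu^3$. By \eqref{4.1}, this group contributes at most $C\Delta\nu^{4/3}=C\Delta P^{8/9}$. The second group is given by $|X(s)-x'|\le r(v')$, and it contributes at most
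\[
C\Delta\int_{|v'|\le P}r(v')\,dv'\le C\Delta P^{5/6}.
\]

For the remaining points, we use the flow to change variables to the initial time $s_0$ of $I$. Let $(\tilde X,\tilde V)$ be a trajectory that belongs to this third group at some time. We claim that there is a function $\chi$ on $I$ with $|\chi|\le C|X-\tilde X|$, which is monotone with $|\dot\chi|\ge\nu/4$ on each of at most two intervals covering $I$. If $\Lambda=v$, we take a suitable component of $X-\tilde X$. If the values of $\dot q$ for the two trajectories differ by at least $\nu/2$ at that time, we take a suitable component of $q-\tilde q$. Otherwise their normal speeds differ by at least $\nu/4$ throughout $I$. The larger normal speed is then never zero, so the corresponding trajectory bounces at most once, and we take $\chi:=y-\tilde y$.

While $(\tilde X,\tilde V)$ is in the third group, we also have $|X-\tilde X|\ge r(\tilde V)\ge\frac49r_0$, where $r_0:=r(\tilde V(s_0))$. The integral of $|X-\tilde X|^{-2}$ over these times is therefore at most
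\[
C\int_I\min\{r_0^{-2},\chi^{-2}\}\,ds\le\frac C{\nu r_0}=CP^{-1/2}(1+|\tilde V(s_0)|)^2.
\]
By the kinetic energy bound, the third group contributes at most $CP^{-1/2}\le C\Delta P^{5/6}$. This proves \eqref{4.2}, and hence \eqref{4.3}.

\subsection{Passage to the limit}

Let $f_k$ be the above solutions with $\eps=\eps_k\to0$ and $T=k$, and let $F_k$ and $\rho_k$ be their fields and densities. They obey \eqref{4.3} on every interval $[0,T]\subseteq[0,k]$, and $0\le f_k\le\|f_0\|_{L^\infty}$. So a subsequence converges weak-$*$ to some $f$ with the same bounds, and its density $\rho$ has mass $M$.

For fixed $\delta>0$, the proof of Lemma \ref{L1} shows that the functions $\nabla N_\delta\rho_k$ are uniformly Lipschitz on each $[0,T]\times\overline\Omega$. Hence they converge uniformly there to $\nabla N_\delta\rho$. From \eqref{2.3} it now follows that $F_k\to-\nabla(\phi^0+N_0\rho)$ uniformly on these sets. We can therefore pass to the limit in the weak formulation, and $f$ is the desired solution.

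\end{document}
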